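# Large-data global weak solutions for undamped viscoelastic flow and non-resistive MHD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional incompressible viscoelastic Navier–Stokes system without stress diffusion has a global weak solution in the energy class for every $L^2$ datum. The same holds for viscous non-resistive magnetohydrodynamics (MHD). The equations hold in distributions, with no defect measure. Leray's energy inequality holds outside an arbitrarily short initial interval, and up to an arbitrarily small error inside it. For a dense set of data, in dimensions two and three, we obtain global Leray–Hopf solutions and show that they are not unique.

## 1. Introduction

Let $\Omega=\mathbb R^d$ or $\mathbb T^d$, with $d\in\{2,3\}$. We study

$$\partial_tu+\operatorname{div}(u\otimes u)-\Delta u+\nabla p=\operatorname{div}(FF^T),\qquad \operatorname{div}u=0,\tag{1}$$

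$$\partial_tF+u\cdot\nabla F=\nabla u\,F.\tag{2}$$

Here $F$ is a $d\times N$ matrix with divergence-free columns. For $N=d$ this is the Oldroyd model of viscoelasticity. For $N=1$ it is viscous non-resistive MHD. The value of the positive viscosity plays no role.

We write $\|\cdot\|$ for the $L^2(\Omega)$ norm. A *datum* is a divergence-free pair $(u_0,F_0)\in L^2$. A *global weak solution* is a bounded, weakly continuous, divergence-free curve $(u,F):[0,\infty)\to L^2$ such that:

- it starts at the datum, and $\nabla u\in L^2((0,\infty)\times\Omega)$;
- (1) holds against divergence-free test fields, and (2) holds in distributions.

Put

$$\mathcal E(t)=\tfrac12\|u(t)\|^2+\tfrac12\|F(t)\|^2+\int_0^t\|\nabla u\|^2,\qquad E_0=\mathcal E(0).$$

### Previous results

Lai, Lin and Wang [1] study (1)–(2) with a damping term $\nu\Delta F$ added. As they explain, this term was introduced in pursuit of large-data weak solutions of the undamped system, whose existence they list as open in dimension three. The obstacle is that the energy bounds $FF^T$ only in $L^1$. The best results known to us are these.

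- Global classical solutions exist near equilibrium [2, 3, 4]. Global weak solutions exist under smallness assumptions [5]; see [6] for a heat-conducting version in dimensions two and three.
- A preprint of Hu and Lin [7] states a large-data Leray–Hopf existence theorem on $\mathbb R^2$, for $F_0-\mathrm{Id}\in L^2$ and $\det F_0=1$. It leaves higher dimensions open.
- For arbitrary data, Kalousek [8] constructs dissipative solutions, whose momentum equation contains a defect measure.
- Large-data weak solutions are known for other constitutive laws, such as the corotational and FENE models [9, 10].
- Convex integration gives non-unique solutions of viscous MHD [11], but without $\nabla u\in L^2_{t,x}$. For $F=0$, Leray–Hopf non-uniqueness from a particular singular datum on $\mathbb R^3$ is proved in [12].

### New results

**Theorem 1.** Let $(u_0,F_0)$ be any datum. If $d=2$, assume $F_0\ne0$ a.e. For every $\varepsilon>0$ there is a global weak solution that attains the datum strongly in $L^2$ and satisfies

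$$\mathcal E(t)\le E_0+\varepsilon\quad(0\le t<\varepsilon),\qquad \mathcal E(t)\le E_0\quad(t\ge\varepsilon).$$

If $F_0\not\equiv0$, then $(u,F)\in C([0,\infty);L^2)$ and $\mathcal E(t)=E_0$ for all $t\ge\varepsilon$. If $N=d$ and $\det F_0=1$, then $\det F=1$.

This follows from a more precise statement. Call a field $G$ *nondegenerate* if one of the following holds:

- **(A)** $G\neq0$ a.e.;
- **(B)** $d=3$ and $G\not\equiv0$.

Call a datum an *equilibrium* if $u_0$ is constant and $\operatorname{div}(F_0F_0^T)$ is a gradient. In that case $(u_0,F_0(x-tu_0))$ is a solution with $\mathcal E\equiv E_0$.

**Theorem 2.** Suppose $F_0$ is nondegenerate and the datum is not an equilibrium. Let $\delta>0$, and let $\sigma_0\in C[0,\delta]$ satisfy $\sigma_0(0)=0$ and $\sigma_0>0$ on $(0,\delta]$. There is $\kappa>0$ such that, for every bounded continuous extension $\sigma:[0,\infty)\to[-\kappa,\infty)$ of $\sigma_0$, there is a global weak solution with

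$$(u,F)\in C([0,\infty);L^2),\qquad u\in C((0,\infty);H^1),\qquad \mathcal E=E_0+\sigma .$$

In case (A), also $u\in C((0,\infty);W^{1,p})$ for all $2\le p<\infty$. If two extensions agree on $[0,T']$ and $0<T<T'$, their solutions can be chosen to agree on $[0,T]$.

**Corollary 3.** For an $L^2$-dense set of data there are two distinct global Leray–Hopf solutions in $C([0,\infty);L^2)$. One has $\mathcal E$ constant, and the other has $\mathcal E$ nonincreasing. On $\mathbb T^d$ with $N=d$, such data are also dense among those with $\det F_0=1$.

**What is not proved.** We do not obtain the exact energy inequality on the initial interval for every datum. We do not show that the damped solutions of [1] converge as $\nu\to0$. On $\mathbb R^d$ we take $F\in L^2$, as in the energy law of [1], so the constraint $\det F=1$ is covered only on the torus.

### Method

We never relax equation (2).

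First, we add to (1) a dissipative stress of small mass that penalizes the supremum of the strain rate. In the limit we obtain a solution with a positive semidefinite extra stress $R$, whose velocity is regular enough to be smoothed.

Second, we replace $R$ by actual elastic stress carried by thin fibres. Two successive shears of size $\lambda$ on a set of volume $\lambda^{-4}$ make $|F|\sim\lambda^2$ there. They create stress of order one, while $\|\nabla u\|^2$ for the shears is only of order $\lambda^{-2}$. This is why the iteration stays in the energy class.

Subsolutions and prescribed energy come from De Lellis and Székelyhidi [13]. Their use for existence and density theorems follows [14, 15]. The fibres are analogues of concentrated Mikado flows [16, 17]. Preserving the induction equation by volume-preserving diffeomorphisms is an idea used for ideal MHD in [18].

**Notation.** Matrix norms are Frobenius norms. We write $Du$ for the symmetric gradient and $\Lambda_u(t)=\|Du(t)\|_\infty$. For a volume-preserving diffeomorphism $X$, the push-forwards of fields $G$ and symmetric stresses $S$ are

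$$X_*G=(\nabla X\,G)\circ X^{-1},\qquad X_*S=(\nabla X\,S\,\nabla X^T)\circ X^{-1}.$$

If $X_t$ is the flow of a smooth $u$, then $X_{t*}G$ solves (2).

## 2. The transport equation

Let $u\in L^2(s,T;H^1)$ be divergence-free, with $T<\infty$. We use two results of DiPerna and Lions [19].

1. There are measure-preserving maps $X_t$, with $X_s=\mathrm{id}$, such that $t\mapsto X_t(a)$ is an integral curve of $u$ for a.e. $a$.
2. For $f\in L^2_{t,x}$ and spatial mollifiers $\omega_\epsilon$, the commutator $u\cdot\nabla(f*\omega_\epsilon)-\operatorname{div}(uf)*\omega_\epsilon$ tends to zero in $L^1_{t,x}$.

Below, solutions of (2) are divergence-free and weakly continuous in $L^2$. Column by column, (2) has the conservative form $\partial_tF_k+\operatorname{div}(F_k\otimes u-u\otimes F_k)=0$. It therefore passes to the limit when $u$ converges strongly in $L^2_{\rm loc}$ and $F$ converges weakly.

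**Lemma 4.**

(a) A solution of (2) is determined by $F(s)$. Conditions (A), (B) and $\det F=1$ are each preserved in time.

(b) If $\Lambda_u\in L^1(s,T)$, there is a solution for every divergence-free $F(s)\in L^2$. It lies in $C([s,T];L^2)$ and satisfies

$$\|F(t)\|^2=\|F(s)\|^2+2\int_s^t\!\!\int Du:FF^T,\qquad \|F(t)\|\le e^{\int_s^t\Lambda_u}\|F(s)\|.\tag{3}$$

(c) Suppose also that divergence-free $u_n\to u$ in $L^2_tH^1$, with $\sup_n\int_s^T\Lambda_{u_n}<\infty$. Then the solutions $F_n$ with the same initial value converge to $F$ in $C([s,T];L^2)$.

*Proof.* (a) Mollify (2), integrate along trajectories, and use the commutator estimate. For each $t$ and a.e. $a$ this gives $F(t,X_t(a))=f(t,a)$, where

$$\partial_t f=\nabla u(t,X_t(a))f,\qquad f(s,a)=F(s,a).$$

For a.e. $a$ this linear ODE has integrable, trace-free coefficients. All assertions follow.

(b) For existence, mollify $u$ in space, push $F(s)$ forward, and take a weak limit. The ODE gives (3). Weak continuity and continuity of the norm give strong continuity.

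(c) By (2), (3) and uniqueness, $f_n=F_n-F$ tends to zero weakly in $L^2$, uniformly in time. For every $M>0$,

$$\|(Du_n-Du)F\|\le M\|Du_n-Du\|+(\Lambda_{u_n}+\Lambda_u)\|F1_{|F|>M}\|.$$

Since $F([s,T])$ is compact in $L^2$, we get $Du_nF\to DuF$ in $L^1_tL^2$. Insert (3) into $\|f_n\|^2=\|F_n\|^2-\|F\|^2-2\langle f_n,F\rangle$ and expand $F_n=F+f_n$. Uniformly in $t$,

$$\|f_n(t)\|^2=o(1)+2\int_s^t\!\!\int Du_n:f_nf_n^T .$$

Gronwall's inequality finishes the proof. ∎

## 3. A subsolution for arbitrary data

Fix a datum and a bounded continuous function $e$ with $e(0)=E_0$. A *subsolution for $e$* is a triple $(u,F,R)$ with the following properties.

- **(S1)** The pair $(u,F)$ satisfies the definition of a global weak solution, except that $FF^T$ is replaced by $FF^T+R$ in (1).
- **(S2)** The velocity is smooth for $t>0$, lies in $C((0,\infty);H^m)$ for all $m$, and satisfies $\int_1^\infty\Lambda_u<\infty$. The stress $R\in C((0,\infty);L^1)$ is symmetric and positive semidefinite.
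- **(S3)** The gap $g=e-\mathcal E-\frac12\int\operatorname{tr}R$ satisfies $\inf_{t\ge s}g(t)>0$ for every $s>0$.

By Lemma 4, $F\in C((0,\infty);L^2)$, and $F(t)$ is nondegenerate if $F_0$ is.

**Proposition 5.** In the setting of Theorem 2 there is $\kappa>0$ such that each extension $\sigma\ge-\kappa$ admits a subsolution for $e=E_0+\sigma$.

*Proof.* **Step 1: penalization.** Let $J_n$ be the projection onto frequencies of size at most $n$, and let $\mathbb P$ be the Leray projection. With $q=2n$, define

$$\Sigma_n(u)=\frac{|Du|^{q-2}Du}{(\|Du\|_q^q+n^{-q})^{1-1/q}}.$$

This tensor is symmetric and trace-free, and

$$\|\Sigma_n\|_{q/(q-1)}\le1,\qquad \int\Sigma_n:Du\ge(\|Du\|_q-1/n)_+.\tag{4}$$

For the second inequality, put $y=(\|Du\|_q^q+n^{-q})^{1/q}$. The integral is nonnegative and equals $y-n^{-q}y^{1-q}\ge y-1/n$.

On divergence-free fields in the range of $J_n$, solve the locally Lipschitz ODE

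$$\partial_tu_n=\Delta u_n+J_n\mathbb P\operatorname{div}\big(F_nF_n^T-u_n\otimes u_n+\mu_n(t)\Sigma_n(u_n)\big),$$

$$\partial_tF_n=J_n(\nabla u_nF_n-u_n\cdot\nabla F_n),$$

with datum $J_n(u_0,F_0)$. The weight is

$$\mu_n=\frac{\sigma_0}{d}\ \text{ on }[0,\delta],\qquad \mu_n=\frac{W_n}d\ \text{ on }(\delta,\infty),\qquad W_n=\int_0^\delta\mu_n\int\Sigma_n:Du_n .$$

The energy identity gives

$$\mathcal E_n(t)+\int_0^t\mu_n\int\Sigma_n:Du_n\le E_0.\tag{5}$$

So the solutions are global, and $0\le W_n\le E_0$.

The time derivatives are bounded in $H^{-3}$. Along a subsequence, $W_n\to W$, $\mu_n\to\mu$, and $(u_n,F_n)(t)\rightharpoonup(u,F)(t)$ for every $t$. By the Aubin–Lions lemma, $u_n\to u$ in $L^2_{\rm loc}$. We may also assume that, as measures,

$$F_nF_n^T\rightharpoonup FF^T+R_0,\qquad \mu_n\Sigma_n\rightharpoonup\Sigma .$$

Here $R_0\ge0$, since it is the limit of $(F_n-F)(F_n-F)^T$. On a bounded set $B$, (4) gives $\int_B|\Sigma_n|\le|B|^{1/q}$. Hence the time marginal of $|\Sigma|$ is at most $\mu\,dt$.

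Put $R=R_0+\Sigma+|\Sigma|\,\mathrm{Id}\ge0$. Scalar multiples of the identity only change the pressure. Thus (2) holds, and (1) holds with the extra stress $R$. Since $\operatorname{tr}R=\operatorname{tr}R_0+d|\Sigma|$, lower semicontinuity in (5) gives $R=R(t)\,dt$ and

$$\mathcal E(t)+\tfrac12\operatorname{tr}R(t)(\Omega)\le\begin{cases}E_0+\sigma_0(t)/2&\text{for a.e. }t<\delta,\\ E_0-W/2&\text{for a.e. }t>\delta.\end{cases}\tag{6}$$

Next use $\|Du_n\|_{L^r(B)}\le|B|^{1/r-1/q}\|Du_n\|_q$ in (4) and (5). Let $n\to\infty$, then $r\to\infty$, then $B\uparrow\Omega$. This gives

$$\int_0^\delta\mu\Lambda_u\le W,\qquad\int_0^\infty\mu\Lambda_u\le E_0.\tag{7}$$

**Step 2: $W>0$.** Suppose $W=0$. By (7) and $\|\nabla u\|^2=2\|Du\|^2$, the velocity is spatially constant on $(0,\delta)$. It vanishes on $\mathbb R^d$, and its mean is conserved on $\mathbb T^d$. Hence $u=u_0$, $F=F_0(x-tu_0)$ and $\mathcal E=E_0$ on this interval.

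By (6), the mass of $R(t)$ is at most $\sigma_0(t)$. Also $\operatorname{div}(FF^T+R)$ is a gradient for a.e. $t<\delta$. Letting $t\to0$ shows that the datum is an equilibrium, a contradiction.

Set $\kappa=W/4$. By (7), $\int_s^\infty\Lambda_u<\infty$ for every $s>0$.

**Step 3: continuity.** Lemma 4 gives $F\in C((0,\infty);L^2)$. The symmetric measure $\mathcal T=FF^T-u\otimes u+R$ has uniformly bounded mass, and $\partial_tu-\Delta u=\mathbb P\operatorname{div}\mathcal T$ in $H^{-3}$. Mollify this equation in space and test it with the mollified velocity. In the limit,

$$\big|\|u(t)\|^2-\|u(s)\|^2\big|\le C\int_s^t(\Lambda_u+\|\nabla u\|^2).$$

So $u\in C((0,\infty);L^2)$. Duhamel's formula reads

$$u=u_L+\mathbb P\operatorname{div}\Theta,\qquad u_L=e^{t\Delta}u_0,\qquad\Theta(t)=\int_0^te^{(t-s)\Delta}\mathcal T(s)\,ds,$$

and $\Theta\in C([0,\infty);L^1)$.

**Step 4: smoothing.** Let $C_*$ be a large constant. By (6) there is a continuous nondecreasing $\eta$, with $0<\eta(t)\le\min(t,1)$ for $t>0$, such that

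$$\tfrac12\operatorname{tr}R(t)(\Omega)\le e-\mathcal E-C_*\eta\quad\text{a.e.}\tag{8}$$

Take a smooth, locally finite partition of unity $(\chi_j)_{j\ge1}$ on $(0,\infty)$, with $\operatorname{supp}\chi_j\subset[s_j,s_j']\subset(0,\infty)$. For nonnegative space-time mollifiers $\omega_j$, put

$$\tilde u_j=u_L+(u-u_L)*\omega_j,\qquad u^{(j)}=u+\sum_{i\le j}\chi_i(\tilde u_i-u).$$

Let $F^{(0)}=F$. Let $F^{(j)}$ equal $F^{(j-1)}$ up to time $s_j$, and solve (2) with velocity $u^{(j)}$ afterwards. As the radius of $\omega_j$ tends to zero, $\sup_t\|F^{(j)}-F^{(j-1)}\|\to0$. This follows from Lemma 4(c) on $[s_j,s_j']$, and from (3) applied to the difference at later times.

Write $B=FF^T-u\otimes u\in C((0,\infty);L^1)$. Choose the radii successively so that each of the following is at most $2^{-j}\eta(s_j)$:

- $\sup_t\|F^{(j)}-F^{(j-1)}\|$ and $\|\chi_j\nabla(\tilde u_j-u)\|_{L^2_{t,x}}$;
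- the suprema over $[s_j,s_j']$ of $\|\tilde u_j-u\|$, $\|B*\omega_j-B\|_1$ and $|\chi_j'|\,\|\Theta*\omega_j-\Theta\|_1$.

The right side of (8) is continuous, so we can also require

$$\tfrac12\int\operatorname{tr}(R*\omega_j)\le e-\mathcal E-(C_*-1)\eta\quad\text{on }[s_j,s_j'].$$

The limits $u^\sharp=\sum\chi_j\tilde u_j$ and $F^\sharp=\lim F^{(j)}$ solve (2). At time $t$ they are within $\eta(t)$ of $u$ and $F$ in $L^2$, so they attain the datum. The velocity $u^\sharp$ satisfies (S2), provided the radii are also small enough that the enlarged intervals have bounded overlap; dyadic intervals $[s_j,s_j']$ allow this. Define

$$Z=\sum_j\chi_j\,B*\omega_j-\big(F^\sharp F^{\sharp T}-u^\sharp\otimes u^\sharp\big)+\sum_j\chi_j'(\Theta*\omega_j-\Theta),$$

$$R^\sharp=\sum_j\chi_j\,R*\omega_j+Z+|Z|\,\mathrm{Id}\ \ge0 .$$

Since $\sum\chi_j'=0$ and $\tilde u_j-u=\mathbb P\operatorname{div}(\Theta*\omega_j-\Theta)$, the triple $(u^\sharp,F^\sharp,R^\sharp)$ satisfies (S1). Also $R^\sharp\in C((0,\infty);L^1)$.

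Finally, $\|Z\|_1+|\mathcal E^\sharp-\mathcal E|\le C\eta$, with $C$ depending only on $E_0$ and $d$. So (S3) holds if $C_*$ is large. ∎

## 4. Producing stress with thin fibres

**Lemma 6 (localized shear).** Let $U\subset\mathbb R^d$ be bounded and open, let $A=m\otimes\nu$ with $m\cdot\nu=0$, and let $L,\epsilon>0$. There is a divergence-free $b\in C_c^\infty(U)$, with $|b|\le1$ and $|\nabla b|\le|A|+1$, whose flow $\Phi_\theta$ has the following property. For each $|\theta|\le L$,

$$\nabla\Phi_\theta\in\{\mathrm{Id}+\theta A,\ \mathrm{Id}-\theta A\}$$

on $U$, outside a set of measure at most $\epsilon$.

*Proof.* Assume $|\nu|=1$. Choose a smooth periodic $\psi$ with $|\psi''|\le1$ and $|\psi''|=1$ outside a small fraction of a period. Choose $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ near a compact set $U'$ of almost full measure. Put

$$\phi=n^{-2}\chi(a)\psi(n\nu\cdot a),\qquad b=(\nu\cdot\nabla\phi)m-(m\cdot\nabla\phi)\nu .$$

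Then $\operatorname{div}b=0$, $b=O(1/n)$ and $\nabla b=\chi\psi''A+O(1/n)$. For large $n$, trajectories from $U'$ stay in the interior of $\{\chi=1\}$ for $|\theta|\le L$. Near $U'$ we therefore have

$$\Phi_\theta(a)=a+\theta n^{-1}\psi'(n\nu\cdot a)m,\qquad \nabla\Phi_\theta=\mathrm{Id}+\theta\psi''(n\nu\cdot a)A.$$

The lemma follows for large $n$. ∎

For a symmetric tensor $M\in L^1$, define the seminorm

$$[M]=\Big|\int\operatorname{tr}M\Big|+\sup\Big\{\int M:D\varphi\ :\ \varphi\in C_c^\infty(\Omega;\mathbb R^d),\ |D\varphi|\le1\Big\}.$$

Clearly $[M]\le C\|M\|_1$.

Let $I=(t_0,t_1)$ with $0<t_0<t_1<\infty$. Let $X_t$ be the flow of a velocity as in (S2), with $X_{t_0}=\mathrm{id}$.

**Proposition 7.** Let $G\in L^2$ be nondegenerate, let $S\in C_c(I;L^1)$ be symmetric and positive semidefinite, and let $0<\eta<1$. Take any $p\in[2,\infty)$ in case (A), and $p=2$ in case (B).

There is a compact set $\mathcal K\subset\Omega$ with the following property. For each small $\rho>0$ there is a divergence-free, mean-zero $v\in C_c^\infty(I\times\Omega)$, supported in $I\times\mathcal K$, whose flow $\Psi_t$ from time $t_0$ satisfies

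$$\Psi_{t*}G=G+H_t+r_t .$$

Uniformly in $t\in\bar I$, as $\rho\to0$:

1. $\|v\|_{W^{1,p}}+\|\partial_tv\|_{W^{1,p}}\to0$;
2. $HH^T\in C_c(I;L^1)$, $\|H_t\|\le C$, and $|\{H_t\ne0\}|\to0$;
3. $\|r_t\|\le C\eta+o(1)$;
4. $[X_{t*}(H_tH_t^T-S_t)]\le C\eta+o(1)$.

The constant $C$ depends only on $X$ and $S$.

*Proof.* Fix an integer $k>p/2$, so that $k\ge2$.

**Step 1: a local model.** Fix a unit vector $\xi$. For a.e. $x$ we define a field $G^x$ that has an $L^2$ Lebesgue point at $x$, with $G^x(x)\neq0$.

In case (A), take $G^x=G$.

In case (B), fix a Lebesgue point $x_0$ with $G(x_0)\ne0$. For $x\neq x_0$, choose a smooth embedded closed curve through $x$ and $x_0$ that is straight and parallel to $\xi$ near $x$. On the torus, choose it inside an open fundamental cube. A tubular neighbourhood has coordinates

$$\Gamma(s,y),\qquad s\in\mathbb R/\mathbb Z,\quad y\text{ in a small disc of }\xi^\perp,$$

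with $\Gamma(s,y)=x+s\xi+y$ near $(0,0)$. Put $\mathcal Z=|\det\nabla\Gamma|^{-1}\partial_s$. Every field $f(y)\mathcal Z$ is divergence-free. The flow $\Phi_\theta$ of $\mathcal Z$ preserves $y$, and $\Phi_\tau(x_0)=x$ for some $\tau$. Take $G^x=\Phi_{\tau*}G$ on this neighbourhood.

In both cases there are matrices $A_j=m_j\otimes\nu_j$, with $m_j\cdot\nu_j=0$, such that

$$\Pi:=A_k\cdots A_1\quad\text{satisfies}\quad \Pi G^x(x)=\xi\otimes\zeta,\qquad\zeta\in\mathbb R^N,\ |\zeta|=1.$$

Indeed, take $m_k=\xi$ and a unit $\nu_k\perp\xi$. For $j=k-1,\dots,2$, take $m_j=\nu_{j+1}$ and a unit $\nu_j\perp m_j$. Choose $\nu_1$ not parallel to $\nu_2$, with $G^x(x)^T\nu_1\ne0$. Finally choose $m_1\perp\nu_1$ with $m_1\cdot\nu_2=|G^x(x)^T\nu_1|^{-1}$.

Every sufficiently small cube $Q$ centred at $x$, with an edge parallel to $\xi$, satisfies

$$\int_Q|\Pi G^x-\xi\otimes\zeta|^2\le\eta^2|Q|.\tag{9}$$

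In case (B) it also lies in the straight part of $\Gamma$. Call such cubes *good*.

**Step 2: reduction to cubes.** Use a partition of unity by squares in time, step functions in space, and the spectral theorem. These approximate $S$ in $C(\bar I;L^1)$ by finite sums of tensors $\alpha(t)^21_O\,\xi\otimes\xi$, with $\alpha\in C_c^\infty(I)$ and $O$ bounded and open. By Vitali's covering theorem, each $O$ is almost filled by finitely many disjoint good cubes. We obtain a finite family of good cubes, possibly overlapping, with

$$\sup_t\Big\|S_t-\sum_i\alpha_i(t)^21_{Q_i}\xi_i\otimes\xi_i\Big\|_1\le\eta,\qquad\sum_i\alpha_i(t)^2|Q_i|\le C.\tag{10}$$

**Step 3: reduction to tubes.** Write one of these cubes as $Q=(-\ell,\ell)\times Y$, in coordinates $(s,y)$ with $\partial_s=\xi$. For $|D\varphi|\le1$, put

$$h(y)=\int_{-\ell}^\ell(\partial_sX_t\otimes\partial_sX_t):D\varphi(X_t)\,ds=\big[\partial_sX_t\cdot\varphi(X_t)\big]_{-\ell}^{\ell}-\int_{-\ell}^\ell\partial_s^2X_t\cdot\varphi(X_t)\,ds.$$

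For any bounded weight $f(y)$,

$$\int X_{t*}(f1_Q\,\xi\otimes\xi):D\varphi=\int_Yfh.$$

Subtracting an infinitesimal rigid motion from $\varphi$ does not change $h$. After this subtraction, the Korn and Morrey inequalities bound $\varphi$ in $C^{1/2}$ on a ball containing all the sets $X_t(Q)$. On the torus we first lift to $\mathbb R^d$. The second formula for $h$ now shows that these functions are equicontinuous, uniformly in $\varphi$ and $t$. The same holds for $\int|\partial_sX_t|^2ds$, which represents the trace.

Partition each $Y$ into small cells $Y_l$. By equicontinuity we can choose the cells so fine that the following holds: replacing each $1_{Y_l}$ by any nonnegative weight on $Y_l$ of the same mass changes the push-forward of the sum in (10) by at most $\eta$ in $[\,\cdot\,]$.

Put $q(y)=\int_{-\ell}^\ell|\Pi G^x-\xi\otimes\zeta|^2ds$. Choose points $y_l$ in the interiors of all cells of all cubes, one at a time, so that:

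- $|Y_l|\,q(y_l)\le\int_{Y_l}q$;
- $y_l$ is a Lebesgue point of $q$ and of $\int_{-\ell}^\ell|G^x|^2ds$;
- in case (A), parallel segments $[-\ell,\ell]\times\{y_l\}$ are pairwise disjoint;
- in case (B), $y_l$ is a Lebesgue point of $\int_{\mathbb R/\mathbb Z}|G\circ\Gamma|^2ds$, and the loops $\Gamma(\cdot,y_l)$ are pairwise disjoint.

The first condition holds on a set of positive measure. The others exclude null sets. In particular, the $y$-projection of a previously chosen smooth loop is null in the plane. This is where $d=3$ is used in case (B).

From now on $l$ runs over all cells. We write $\alpha_l,\xi_l,\zeta_l,\Pi_l,G^l$ for the objects attached to the corresponding cube. For small $\rho$, define

$$V_l=(-\ell,\ell)\times B_\rho(y_l),\qquad U_l=V_l\setminus\bigcup_{l'\ne l}\overline{V_{l'}},\qquad c_l^2=\frac{|Y_l|}{|B_\rho|}.$$

Tubes overlap in volume $O(\rho^d)$, so $c_l^2|V_l\setminus U_l|\to0$. We will construct $H$ of the form

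$$H_t=\sum_l\pm\alpha_l(t)c_l1_{U_l}\,\xi_l\otimes\zeta_l,$$

with signs depending on position and time. Whatever the signs are,

$$H_tH_t^T=\sum_l\alpha_l(t)^2c_l^21_{U_l}\,\xi_l\otimes\xi_l .$$

This gives assertions 2 and 4. In the next two steps, $C'$ and the $O(\cdot)$ terms may depend on all the choices above, but not on $\rho$ or $t$.

**Step 4: bringing field to the tubes.** In case (A), set $b^0=0$.

In case (B), choose $f_\rho\in C_c^\infty(B_{\sqrt\rho};[0,1])$ on $\mathbb R^2$, equal to $1$ on $B_\rho$, with $|\nabla f_\rho(y)|\le C'/(|y||\log\rho|)$. Set

$$b^0=\sum_l\tau_lf_\rho(y-y_l)\mathcal Z_l .$$

For small $\rho$ the summands have disjoint supports, and $\|b^0\|_{H^1}\to0$. On the $l$-th support, the flow at time $\theta\in[0,1]$ is

$$a\mapsto\Phi_{\theta\tau_lf_\rho(y(a)-y_l)}(a).$$

Its gradient is bounded by $C'(1+|\nabla f_\rho|)$. The Lebesgue point condition gives $\int_{|y-y_l|<r}|G|^2\le C'r^2$. Summing over dyadic shells,

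$$\int_{|y-y_l|<\sqrt\rho}(1+|\nabla f_\rho|^2)|G|^2\le C'\big(\rho+|\log\rho|^{-1}\big).$$

So this flow changes $G$ by $o(1)$ in $L^2$, uniformly in $\theta$.

In both cases, the transported field at $\theta=1$ equals $G^l$ on $V_l$.

**Step 5: amplification.** Put $\lambda_l=c_l^{1/k}$. For $1\le j\le k$, let $b_l^j$ be given by Lemma 6 on $U_l$, with matrix $\lambda_lA_j$ and $L=1+\sup|\alpha_l|$. The parameter $\epsilon$ will be chosen after $\rho$.

Take nonnegative $\vartheta_0,\dots,\vartheta_{k-1}\in C_c^\infty(I)$ of integral one. Choose their supports disjoint, in this order, and before the supports of all the $\alpha_l$. Define

$$v=\vartheta_0b^0+\sum_l\Big(\sum_{j=1}^{k-1}\vartheta_jb_l^j+\alpha_l'b_l^k\Big).$$

Each field here is a sum of divergence-free fields compactly supported in Euclidean charts, so $v$ has mean zero. Also

$$\|b_l^j\|_{W^{1,p}}\le C'\lambda_l|U_l|^{1/p}\le C'\lambda_l^{1-2k/p}\to0.$$

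This proves assertion 1.

Once the flow of $b^0$ has finished, the subsequent motion preserves each $U_l$ and fixes all other points. On $U_l$ it is a composition $\Xi$ of the $k$ shear flows, at times $\theta_1,\dots,\theta_{k-1}\in[0,1]$ and $\theta_k=\alpha_l(t)$. By the order of the supports, $\theta_1\cdots\theta_k=\alpha_l(t)$. The flows preserve volume, so outside a set of measure at most $k\epsilon$,

$$\nabla\Xi=(\mathrm{Id}\pm\theta_k\lambda_lA_k)\cdots(\mathrm{Id}\pm\theta_1\lambda_lA_1)=\pm\alpha_lc_l\Pi_l+O(\lambda_l^{k-1}).$$

Everywhere, $|\nabla\Xi|\le C'e^{C'\lambda_l}$, independently of $\epsilon$. By absolute continuity of $\int|G^l|^2$, we can choose $\epsilon$ so small that the exceptional set contributes $o(1)$ to the following estimate:

$$\|\nabla\Xi\,G^l\mp\alpha_lc_l\xi_l\otimes\zeta_l\|_{L^2(U_l)}\le|\alpha_l|c_l\|\Pi_lG^l-\xi_l\otimes\zeta_l\|_{L^2(V_l)}+C'\lambda_l^{k-1}\|G^l\|_{L^2(V_l)}+o(1).$$

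By the choice of $y_l$, we have $\|G^l\|_{L^2(V_l)}=O(c_l^{-1})$. So the second term on the right is $O(\lambda_l^{-1})$. The square of the first term tends to

$$\alpha_l^2|Y_l|q(y_l)\le\alpha_l^2\int_{Y_l}q.$$

By (9) and (10), these limits sum to at most $C\eta^2$.

Composition with $\Xi^{-1}$ preserves $U_l$, the $L^2$ norm and the constant matrix $\xi_l\otimes\zeta_l$. It only moves the signs, and this defines $H_t$. Since $\|G\|_{L^2(\cup U_l)}\to0$, the last estimate and Step 4 give assertion 3. ∎

## 5. Absorbing the extra stress

**Lemma 8.**

(a) Let $M\in C_c(I;L^1)$ be symmetric, with $[M_t]\le\eta$ for all $t$, where $\eta>0$. There is a symmetric $M'\in C_c(I;L^1)$ with $\operatorname{div}M'=\operatorname{div}M$ and $\|M'_t\|_1\le2\eta$.

(b) Let $w$ be smooth, divergence-free and of mean zero. On $\mathbb R^d$, assume also that $w$ is supported in a fixed compact set and that $\int w\otimes x=0$. Then $\mathcal Rw=2D\Delta^{-1}w$ satisfies $\operatorname{div}\mathcal Rw=w$ and $\|\mathcal Rw\|_1\le C\|w\|_1$.

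*Proof.* (a) Fix $t$. The Hahn–Banach and Riesz theorems give a symmetric measure $\mathfrak m$, of mass at most $\eta$, with $\operatorname{div}\mathfrak m=\operatorname{div}M_t$. For a narrow mollifier $\omega$, the tensor $K=(M_t-\mathfrak m)*\omega\in L^1$ is divergence-free, and $\|M_t-K\|_1<2\eta$. This inequality persists for nearby times. Where $M_t=0$, take $K=0$. Glue these tensors by a partition of unity in time and subtract the result from $M$.

(b) The identity follows from $\operatorname{div}w=0$. The kernel of $\mathcal R$ is locally integrable. On $\mathbb R^d$, the vanishing moments give $|\mathcal Rw(x)|\le C\|w\|_1|x|^{-d-1}$ for large $|x|$. ∎

For a subsolution, write $\mathcal D=e-\mathcal E$ for the energy deficit. By (S3), $\|R\|_1\le2\mathcal D$.

**Proposition 9.** Let $(u,F,R)$ be a subsolution for $e$, with $F_0$ nondegenerate. Let $I$ and $p$ be as in Proposition 7, let $K\subset I$ be compact, and let $\varepsilon>0$. There is a subsolution $(u',F',R')$ for $e$, equal to the old one for $t\le t_0$, such that

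$$\sup_t\|u'-u\|_{H^1\cap W^{1,p}}+\|\nabla(u'-u)\|_{L^2_{t,x}}\le\varepsilon,\tag{11}$$

$$\mathcal D'\le\varepsilon\ \text{ on }K,\qquad \tfrac12\|F'-F\|^2+\mathcal D'\le\mathcal D+\varepsilon\ \text{ for all }t.\tag{12}$$

If two subsolutions and their functions $e$ agree on $[0,t_1]$, the new subsolutions can be chosen to agree on $[0,t_1]$.

*Proof.* **The target stress.** Choose $\beta\in C_c^\infty(I;[0,1])$ equal to $1$ on $K$. Choose $0<\gamma\le\frac12\min(\varepsilon,\inf_{t\ge t_0}g)$, and a fixed function $\chi\ge0$ on $\Omega$ with $\int\chi=2/d$. Put

$$\widehat R=\beta\big(R+(g-\gamma)\chi\,\mathrm{Id}\big)\ge0,\qquad\text{so that}\qquad\tfrac12\int\operatorname{tr}\widehat R=\beta(\mathcal D-\gamma).$$

Let $X_t$ be the flow of $u$ from time $t_0$. Apply Proposition 7 with $G=F(t_0)$, $S_t=(X_t^{-1})_*\widehat R(t)$ and a small $\eta$.

**The new velocity.** Set $w=X_{t*}v$. This field is smooth, divergence-free and supported in a compact set independent of $\rho$. Uniformly in time, $w\to0$ in $H^1\cap W^{1,p}$ and $\partial_tw\to0$ in $L^1$. Its mean vanishes, because

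$$\int w=\int v+\int\nabla(X_t-\mathrm{id})\,v=0.$$

On $\mathbb R^d$ we must also remove its first moments. The matrix $\int w\otimes x$ is antisymmetric, since $\operatorname{div}w=0$. Cancel it by adding a divergence-free field

$$\phi(|x-x_*|)\,A(t)(x-x_*),$$

with $A(t)$ antisymmetric. Here $\phi\ge0$ is a fixed bump, and the resulting support is disjoint from $\bigcup_tX_t(\mathcal K)$. Then $A\in C_c^\infty(I)$, and $A\to0$ in $C^1$. The pull-back of this correction by $X_t$ is supported away from $\mathcal K$. Its flow tends to the identity in $C^1$, so it changes $G$ by $o(1)$ in $L^2$. Include the correction in $w$ and $v$, and include its effect in $r_t$.

Let $u'=u+w$. Its flow on $I$ is $X_t\circ\Psi_t$. Let $F'$ equal $F$ up to time $t_0$, and solve (2) with velocity $u'$ afterwards. Thus $F'=X_{t*}\Psi_{t*}G$ on $\bar I$.

**The new stress.** Take $\rho$ small after $\eta$. Below, $O(\eta)$ is uniform for $t\ge t_0$, with constants independent of $\eta$ and $\rho$. Put $\widetilde H=X_{t*}H_t$, extended by zero outside $I$. Then

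$$\|F'-F-\widetilde H\|=O(\eta).$$

For $t\ge t_1$ this follows from (3) and $\int_{t_1}^\infty\Lambda_u<\infty$.

The set $F(\bar I)$ is compact in $L^2$, and $|\{\widetilde H\ne0\}|\to0$. Hence $\int|F||\widetilde H|\to0$ uniformly in time. Therefore

$$Z_0:=FF^T+\widetilde H\widetilde H^T-F'F'^T\quad\text{satisfies}\quad\|Z_0\|_1=O(\eta).$$

By assertion 4 of Proposition 7, $M=\widetilde H\widetilde H^T-\widehat R$ has $[M]=O(\eta)$. Let $M'$ be given by Lemma 8(a). Define

$$Z=Z_0-M'+\mathcal R\partial_tw-2Dw+u'\otimes u'-u\otimes u,$$

$$R'=(1-\beta)R+Z+|Z|\,\mathrm{Id}\ \ge0.$$

The tensor $Z$ is continuous in time with values in $L^1$. It vanishes for $t\le t_0$, and $\|Z\|_1=O(\eta)$. By construction,

$$\operatorname{div}(F'F'^T+Z)=\operatorname{div}(FF^T+\widehat R)+\partial_tw-\Delta w+\operatorname{div}(u'\otimes u'-u\otimes u).$$

Since $(1-\beta)R+\widehat R-R$ is a scalar multiple of the identity, (S1) holds. So does (S2).

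**The energy.** The trace term in $[M]$ gives $\frac12\|\widetilde H\|^2=\beta(\mathcal D-\gamma)+O(\eta)$. Consequently,

$$\tfrac12\|F'-F\|^2=\beta(\mathcal D-\gamma)+O(\eta),$$

$$\mathcal D'=(1-\beta)\mathcal D+\beta\gamma+O(\eta),\qquad g'=(1-\beta)g+\beta\gamma+O(\eta).$$

For small $\eta$ we get (12), and $g'\ge\gamma/2$ for $t\ge t_0$, which proves (S3). For small $\rho$ we get (11).

On $[0,t_1]$ the construction uses only the old objects on $[0,t_1]$ and the parameters $\gamma,\eta,\rho$. Making common choices proves the last assertion. ∎

## 6. Proofs of the main results

**Proof of Theorem 2.** Start from the subsolution of Proposition 5. If two extensions are given, start both constructions from one subsolution for their minimum. If only one is given, choose any $0<T<T'$. Put

$$T_n=T+2^{-n}(T'-T),\qquad T_n^*=\tfrac12(T_n+T_{n-1}).$$

At stage $n\ge1$, apply Proposition 9 twice, with $\varepsilon=4^{-n}$:

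1. first with $I=(T/(2n),\,T_{n-1})$ and $K=[T/n,\,T_n^*]$;
2. then with $I=(T_n,\,T'+n+1)$ and $K=[T_n^*,\,T'+n]$.

Use $p=n+1$ in case (A) and $p=2$ in case (B). Call the result $(u_n,F_n,R_n)$. By induction, the two constructions can be kept equal on $[0,T_n]$ after stage $n$.

By (12), on $[T/n,T'+n]$ we have

$$0<\mathcal D_n\le2\cdot4^{-n},\qquad\|R_n\|_1\le4\cdot4^{-n},\qquad\|F_{n+1}-F_n\|\le C2^{-n}.$$

Thus, locally uniformly on $(0,\infty)$, $F_n$ converges in $L^2$ and $R_n\to0$ in $L^1$. By (11), $u_n$ converges locally uniformly in $H^1$, and $\nabla u_n$ converges in $L^2((0,\infty)\times\Omega)$. In case (A), interpolation also gives convergence in every $W^{1,p}$ with $2\le p<\infty$.

The limit solves (1)–(2), and $\mathcal E=e$ for $t>0$.

It remains to check the datum. The equations and (S3) give, for every divergence-free test pair $\varphi$,

$$|\langle(u_n,F_n)(t)-(u_0,F_0),\varphi\rangle|\le C_\varphi\,t,\tag{13}$$

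where $C_\varphi$ depends only on $\varphi$ and an upper bound for $e$. This passes to the limit, so the datum is attained weakly. Since $\frac12\|(u,F)(t)\|^2\le e(t)\to E_0$, it is attained strongly. ∎

**Proof of Theorem 1.** If $F_0\equiv0$, take $F=0$ and a Leray–Hopf solution of the Navier–Stokes equations. For an equilibrium, take the explicit solution. Otherwise apply Theorem 2 with $\delta=\varepsilon/2$ and a profile $0\le\sigma\le\varepsilon$ that is positive exactly on $(0,\varepsilon)$. The determinant is preserved by Lemma 4(a). ∎

**Proof of Corollary 3.** Data with $u_0$ nonconstant and $F_0\neq0$ a.e. are dense. To see this, take a nonzero, real-analytic, divergence-free $A\in L^2$. For any $F_0$, we have $F_0+\epsilon A\ne0$ a.e. for all but countably many $\epsilon$. If $\det F_0=1$, no change of $F_0$ is needed.

Fix such a datum and $\delta>0$. Choose $0\le\sigma\le1$ positive exactly on $(0,2\delta)$. Let $\tilde\sigma=\sigma$ on $[0,4\delta]$, and let $\tilde\sigma$ then decrease continuously to $-\kappa$. Theorem 2 gives two solutions that agree on $[0,3\delta]$.

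Restart both at time $2\delta$. They have the same datum $z_\delta=(u,F)(2\delta)$. The first has constant $\mathcal E$. The second has nonincreasing, nonconstant $\mathcal E$.

As $\delta\to0$, (13) gives $z_\delta\rightharpoonup(u_0,F_0)$. Also $\frac12\|z_\delta\|^2\le E_0$, so the convergence is strong. The constraint $\det F=1$ is preserved by Lemma 4(a). ∎

**Remark.** The range $p<\infty$ in Theorem 2 is optimal. Suppose a weak solution has $\Lambda_u\in L^1(s,t)$. Mollifying (1) and using dominated convergence gives the kinetic energy balance. Together with (3), this forces $\mathcal E$ to be constant on $[s,t]$.
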